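\documentclass[a4paper,12pt]{article}
\usepackage{amssymb, amsmath}
\newtheorem{The}{Theorem}[subsection]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Rem}[The]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\eop}{\hfill$\Box$\par\vspace{2ex}}
\newcommand{\step}[2]{\par\vspace{2ex}\noindent$\bullet$ {\bf #1 step}: {\it #2}\par\vspace{1ex}}
\newcommand{\bib}[1]{\par\vspace{1ex}\noindent[#1]\, }
\begin{document}

\begin{center}
{\large\bf The Regularity Theorem of Uhlenbeck and Yau for\\
Pluriharmonic Maps and for Non-K\"ahler Targets}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{3ex}

\noindent{\bf Abstract.} {\small By a theorem of Uhlenbeck and Yau, a map of Sobolev class
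$L^2_1$ from a complex manifold to a Grassmannian which satisfies the Cauchy-Riemann equation
almost everywhere is holomorphic outside an analytic set of codimension $\geq 2$. We show that
this phenomenon needs no complex structure on the target: every weakly pluriharmonic map into
a compact real-analytic Riemannian manifold is real-analytic outside a complex analytic set of
codimension $\geq 2$. Neither stationarity nor a monotonicity formula is assumed. We also prove
that such maps extend to envelopes of holomorphy. For weakly holomorphic maps from an $n$-fold
into an arbitrary compact complex manifold, we show that the singular set has zero
$(2n-2)$-dimensional measure, and that the exponent is optimal for $n\geq 3$. The idea is to
obtain partial regularity by interpolation between complex lines, and then to confine the
singularities to the poles of a plurisubharmonic function, built from the logarithmic energy of
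the slices of the energy current.}

\subsection{Introduction}

Let $X$ be a complex manifold of dimension $n$ and let $N$ be a compact real-analytic
Riemannian manifold without boundary. We embed $N$ isometrically and analytically in some
$\R^L$ ([Nas66]) and denote by $A$ its second fundamental form, extended $\C$-bilinearly.
A smooth map $u:X\to N$ is {\it pluriharmonic} if its restriction to every germ of complex curve
is harmonic. In local coordinates, with $u_j=\partial u/\partial z_j$ and
$u_{\bar k}=\partial u/\partial\bar z_k$, this reads
\[
u_{j\bar k}=A(u)(u_j,u_{\bar k}),\qquad 1\leq j,k\leq n. \tag{1.1}
\]
Holomorphic maps into K\"ahler manifolds are pluriharmonic. There are many other examples,
notably with values in compact Lie groups (see [OV90]). To such a map one attaches its
{\it energy form}
\[
T_u=i\sum_{a=1}^L\partial u^a\wedge\bar\partial u^a\geq 0,
\]
whose trace is a constant multiple of $|\nabla u|^2$. It is closed, because
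$\partial\bar\partial u$ is normal to $N$ while $du$ is tangent.

Singularities occur naturally. If $f:\PP^1\to N$ is harmonic and nonconstant, the map
$z\mapsto f([z_1:z_2])$ is pluriharmonic outside $\{z_1=z_2=0\}$ and has no continuous
extension. Suppose, in general, that $u$ is smooth and pluriharmonic outside an analytic set $S$
of codimension $\geq 2$. The closed positive form $T_u$ then has locally finite mass near $S$
(see [Sib85]), and a cut-off argument (lemma \ref{Lem:removal} below) gives the following.

\vspace{1ex}

\noindent{\bf Remark.} {\it A map which is smooth and pluriharmonic outside an analytic set of
codimension $\geq 2$ lies in $L^2_{1,\mathrm{loc}}(X,N)$ and satisfies $(1.1)$ on all of $X$ in
the sense of distributions.}

\vspace{1ex}

Here $L^2_1=W^{1,2}$. A distributional solution $u\in L^2_{1,\mathrm{loc}}(X,N)$ of $(1.1)$ will
be called {\it weakly pluriharmonic}. For such a map, $T_u$ is a positive current with
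$L^1_{\mathrm{loc}}$ coefficients. Maps that agree almost everywhere are identified. Our main
result is the converse of the remark.

\begin{The}\label{The:main}
Let $N$ be a compact real-analytic Riemannian manifold and let $u:X\to N$ be weakly
pluriharmonic. There is a complex analytic subset $S\subset X$ of codimension $\geq 2$ such that:

\vspace{1ex}
1) $u$ is real-analytic on $X\setminus S$;

\vspace{1ex}
2) $T_u$ is closed on $X$, and $S$ is the set where its Lelong number is positive;

\vspace{1ex}
3) $S$ is empty if every harmonic map $\PP^1\to N$ is constant;

\vspace{1ex}
4) if $n=2$, the map $u$ becomes real-analytic after finitely many blow-ups over each point
of $S$.
\end{The}

The proof also yields an extension theorem of Hartogs type.

\begin{The}\label{The:Hartogs}
Let $N$ be as above and let $\Omega$ be a domain in a Stein manifold. Every weakly pluriharmonic
map $\Omega\to N$ extends to a weakly pluriharmonic map on the envelope of holomorphy of
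$\Omega$.
\end{The}

For instance, a smooth pluriharmonic map on a spherical shell in $\C^n$, $n\geq2$, extends
analytically to the ball minus a finite set.

Our third result concerns complex targets with no K\"ahler metric. A map in
$L^2_{1,\mathrm{loc}}$ between complex manifolds is {\it weakly holomorphic} if its differential
is $\C$-linear almost everywhere. We write $\HH^s$ for Hausdorff measure.

\begin{The}\label{The:nonKahler}
Let $N$ be any compact complex manifold. Every weakly holomorphic map $X\to N$ is holomorphic
outside a closed set $S$ with $\HH^{2n-2}(S)=0$.

For every $n\geq 3$ and every $d<2n-2$ there is such a map, for suitable $X$ and $N$, whose
singular set has Hausdorff dimension $>d$.
\end{The}

The prototype of these statements is the regularity of weakly holomorphic subbundles, which
Uhlenbeck and Yau ([UY86], [UY89]) needed to produce destabilizing subsheaves in the
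Kobayashi-Hitchin correspondence. Locally such a subbundle is a weakly holomorphic map into a
Grassmannian, so theorem \ref{The:main} applies to it. Popovici [Pop03] gave a proof of their
theorem by means of currents and of Shiffman's theorem on separately meromorphic functions
[Shi86]. The current $\mathrm{Tr}(i\beta\wedge\beta^\star)$ of [Pop03] is our $T_u$, and its
closedness is singled out there as the point which was not directly accessible. Weakly
holomorphic maps into compact K\"ahler manifolds are meromorphic by [Shi94], and the analogue of
theorem \ref{The:Hartogs} for meromorphic maps into these manifolds is Ivashkovich's theorem
[Iva92]. Meromorphic maps into non-K\"ahler manifolds are studied in [Iva04]. In another
direction, Rivi\`ere and Tian [RT04] and Caniato [Can26] keep the target projective and allow the
domain to be almost complex.

All these works deal with the Cauchy-Riemann equation and use the complex geometry of the target.
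For a Riemannian target, the relevant results are those on harmonic maps. Weakly harmonic maps
can be discontinuous everywhere ([Riv95]), while stationary ones are smooth outside a closed set
of zero measure in real codimension two ([Bet93]). If $T_u$ were known to be closed, Lelong's
monotonicity formula, small-energy regularity and Siu's theorem [Siu74] would give the
analyticity of $S$ by a familiar argument. The main content of theorem \ref{The:main} is that no
such assumption is needed. As far as we know, it is new even when $N$ is a round sphere.

Two questions are left open. We do not know whether theorem \ref{The:main} holds for $C^\infty$
metrics on $N$, nor whether statement 4) has an analogue for $n\geq 3$.

\subsection{Preliminaries}

We write $\Delta$ for the unit disc and $dd^c=\frac{i}{\pi}\partial\bar\partial$, and we fix
$\alpha\in(0,1)$. Let $\Pi$ be the nearest point projection onto $N$. It is analytic near $N$,
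and we use it to extend tensors on $N$ analytically to a neighbourhood of $N$ in $\R^L$.

To treat both kinds of maps at once, fix a real-analytic $2$-form $B$ on $N$. Define $Z$ by
$\langle Z(a,b),c\rangle=dB(a,b,c)$, put $Q=A-\frac i2Z$, and consider the system
\[
u_{j\bar k}=Q(u)(u_j,u_{\bar k}),\qquad 1\leq j,k\leq n. \tag{2.1}
\]
It is invariant under holomorphic changes of coordinates and reduces to $(1.1)$ when $dB=0$.
Its trace is an analytic elliptic system, so its $C^2$ solutions are real-analytic ([Mor66]).
A {\it weak solution} is a distributional solution in $L^2_{1,\mathrm{loc}}(X,N)$.

\begin{Rem}\label{Rem:hol}
Let $(N,J)$ be a compact complex manifold, endowed with a real-analytic Hermitian metric with
fundamental form $\omega$. Every weakly holomorphic map into $N$ is a weak solution of $(2.1)$
with $B=-\omega$. It is weakly pluriharmonic if $d\omega=0$.
\end{Rem}

\pf Write $z_1=x+iy$. The equation with $j=k=1$ is the Euler-Lagrange equation, for the
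variations $\Pi(u+t\phi)$, of the integral of
$\frac12|u_x|^2+\frac12|u_y|^2+B(u_x,u_y)$. For $B=-\omega$ this integrand equals
$\frac12|u_y-Ju_x|^2$, so a weakly holomorphic map is a minimizer. This holds after any linear
change of coordinates, and $(2.1)$ follows by polarization. \eop

Such a metric always exists: embed $N$ analytically in a Euclidean space and average the induced
metric under $J$. The next lemma collects what is known in dimension one.

\begin{Lem}\label{Lem:disc}
Every weak solution $v:\Delta\to N$ of $(2.1)$ is real-analytic. There are
$\varepsilon_0>0$ and $\sigma\in(0,\frac14)$, depending only on $N$ and $B$, with the following
property. If $\int_\Delta|\nabla v|^2\leq\varepsilon_0$, then $|\nabla v(0)|\leq 1$, and $v$,
viewed as a function on $\R^2$, extends holomorphically to $\{t\in\C^2:|t|<\sigma\}$ with
$|v-v(0)|\leq 1$.
\end{Lem}

\pf Weak solutions on a disc are continuous, hence smooth, by the theorems of H\'elein [Hel91]
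for $B=0$ and of Rivi\`ere [Riv07] in general. Let $D=\frac12\overline\Delta$. The small-energy
estimate of [SU81] uses only the quadratic growth of the right-hand side. With the Schauder
estimates it gives $\|v-v(0)\|_{C^{2,\alpha}(D)}\leq C\sqrt{\varepsilon_0}$.

The uniform radius of analyticity comes from the parameter trick (see [Ang90]). Take a cut-off
function $\chi$ supported inside $D$ with $\chi(0)=1$, and put $v_t(x)=v(x+\chi(x)t)$ for small
$t\in\R^2$. The change of variable turns $(2.1)$ into an equation $F(t,v_t)=0$. For each constant
$p\in N$, the map $F$ is holomorphic near $(0,p)$ in $\C^2\times C^{2,\alpha}(D,\C^L)$, and its
derivative in the second variable at $(0,p)$ is a multiple of the Laplacian. By the implicit
function theorem, $F(t,\cdot)=0$ has a unique solution $G(t,b)$ near $p$ with given boundary
values $b$ near $p$. It is holomorphic in $|t|<\sigma$ and satisfies $|G-p|\leq1$. The
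neighbourhoods are uniform in $p$ since $N$ is compact. If $\varepsilon_0$ is small, uniqueness
gives $v(t)=G(t,v_{|\partial D})(0)$ for small real $t$, which is the required extension.
Analyticity at an arbitrary point follows by rescaling. \eop

\begin{Lem}\label{Lem:removal}
Let $P\subset X$ be a closed set, locally of the form $\{h=-\infty\}$ with $h\not\equiv-\infty$
plurisubharmonic and smooth off $P$. Let $u$ be smooth and pluriharmonic on $X\setminus P$, and
suppose that $T_u$ has locally finite mass near $P$. Then $u$ is weakly pluriharmonic on $X$ and
$T_u$ is closed on $X$.
\end{Lem}

\pf Assume $h\leq-1$ and put $g=\log(-h)$. The function $-g$ is plurisubharmonic and
$i\partial\bar\partial(-g)\geq i\partial g\wedge\bar\partial g$ off $P$, so
$\nabla g\in L^2_{\mathrm{loc}}$. Let $\chi_k=\chi(g/k)$, where $\chi=1$ on $[0,1]$ and $\chi=0$
on $[2,\infty)$. These functions vanish near $P$, tend to $1$ off $P$, and $\nabla\chi_k\to0$ in
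$L^2_{\mathrm{loc}}$. As $u$ is bounded and has locally finite energy, $\chi_ku\to u$ in
$L^2_{1,\mathrm{loc}}$. Testing $(1.1)$ against $\chi_k\phi$ and letting $k\to\infty$ gives the
equation on $X$. Finally, by El Mir's theorem [ElM84], the extension by zero of a closed positive
current of locally finite mass across a closed complete pluripolar set is closed. \eop

For a weak solution, the computation of $dT_u$ would involve the product of the $L^1$ form
$\partial\bar\partial u$ with the $L^2$ form $du$, and cannot be justified. We must therefore
obtain some regularity before any monotonicity formula is available. The tool is a measurable
variant of the Bernstein-Siciak theorem on separately analytic functions, proved by their method
of interpolation (cf.\ [Sic69]). Put $I=[-1,1]$. The cubes $I^m$ carry the Lebesgue probability
measure, and so does the set of segments of $I^m$ parallel to a given axis.

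\begin{Lem}\label{Lem:interp}
For all $m\geq1$ and $\rho\geq2$ there are $\eta\in(0,\frac12]$, $R\geq2$ and $C\geq1$ with the
following property. Let $f:I^m\to\C$ be bounded and measurable. Assume that, for each coordinate
direction:

(a) on almost every segment, $f$ agrees almost everywhere with an analytic function;

(b) outside a set of segments of measure $\leq\eta$, this function extends holomorphically to
$\{|t|<R\}$ with modulus $\leq1$.

\noindent Then $f$ agrees almost everywhere with a function which is holomorphic and bounded by
$C$ on the polydisc $\rho\Delta^m$.
\end{Lem}

\pf We use the two-constants theorem in the following form. Let $H$ be holomorphic on
$2\rho\Delta^p$ with $|H|\leq M$, and let $|H|\leq\delta\leq M$ on a subset of $I^p$ of measure
$\geq c$. Then
\[
|H|\leq M(\delta/M)^\theta\quad\mbox{on }\rho\Delta^p,\qquad \theta=\theta(p,\rho,c)\in(0,1].
\tag{2.2}
\]
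For $p=1$ this holds because a compact subset of $\R$ of length $\ell$ has logarithmic capacity
$\geq\ell/4$. The general case follows one variable at a time, since the slices of measure
$\geq c/2$ form a set of measure $\geq c/2$.

The lemma is trivial for $m=1$. Let $m\geq2$, let $\eta',R',C'$ be the constants for
$(m-1,2\rho)$, and put $\eta=\eta'/2m$. Put $K=8e\rho$ and $\theta=\theta(m-1,\rho,\frac12)$.
Choose $R\geq R'$ so large that $K(\rho/R)^\theta\leq\frac12$. Write points as
$(x,y)\in I^{m-1}\times I$.

By Chebyshev's inequality, the induction hypothesis applies to $f(\cdot,y)$ for all $y$ in a set
$Y$ of measure $\geq\frac12$. Let $F_y$ be the resulting function on $2\rho\Delta^{m-1}$. For $x$
in a set $G$ of measure $\geq\frac12$, let $g_x$ be the extension of $f(x,\cdot)$ given by (b).
The function $g_x(y)$ is a limit of averages of $f$, so it is jointly measurable. By Fubini's
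theorem we may remove a null set from $Y$ so that, for each $y\in Y$, we have $F_y(x)=g_x(y)$ for
almost all $x\in G$.

The set $Y$ has length $\geq1$. For each $d\geq1$ it thus contains points $y_0<\dots<y_d$ with
gaps $\geq1/2d$. For $d=0$ take any point of $Y$. The associated Lagrange polynomials $L_i$
satisfy
\[
\sum_{i=0}^d|L_i(t)|\leq\sum_{i=0}^d\frac{(4\rho d)^d}{i!\,(d-i)!}\leq K^d,\qquad|t|\leq\rho.
\]
Put $P_d(x,t)=\sum_iF_{y_i}(x)L_i(t)$, so that $|P_d|\leq C'K^d$ on
$2\rho\Delta^{m-1}\times\rho\Delta$. For almost all $x\in G$, the polynomial $P_d(x,\cdot)$
interpolates $g_x$. On $\rho\Delta$, the function $g_x$ differs from its Taylor polynomial of
degree $d$ by at most $2(\rho/R)^{d+1}$. Hence, for these $x$ and for $|t|<\rho$,
\[
|P_d(x,t)-g_x(t)|\leq2(K^d+1)(\rho/R)^{d+1}\leq2(K\rho/R)^d.
\]
Apply $(2.2)$ to $P_{d+1}(\cdot,t)-P_d(\cdot,t)$, with $M=4C'K^{d+1}$ and
$\delta=4(K\rho/R)^d$. We get $|P_{d+1}-P_d|\leq4C'K\,2^{-d}$ on $\rho\Delta^m$. So $P_d$
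converges there to a holomorphic function $F$, bounded by $9C'K$ and equal to $f$ almost
everywhere on $G\times I$.

By (a), the set $\{f=F\}$ meets almost every segment in a set of measure $0$ or $1$. Its
indicator function is therefore almost everywhere independent of each variable, hence constant.
As it has positive integral, $f=F$ almost everywhere. \eop

\subsection{Proof of Theorems \ref{The:main}, \ref{The:Hartogs} and \ref{The:nonKahler}}

We first show that the singular set is small enough for its complement to contain Hartogs
figures near every point. We then extend the map from these figures, and find that the extension
has a closed energy current.

\step{First}{regularity where the energy is small}

\begin{Prop}\label{Prop:eps}
There is $\varepsilon_1=\varepsilon_1(n,N,B)>0$ such that every weak solution $u$ of $(2.1)$ on
$\Delta^n$ with $\int_{\Delta^n}|\nabla u|^2\leq\varepsilon_1$ is real-analytic near $0$.
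\end{Prop}

\pf Take $\eta$ and $R$ from lemma \ref{Lem:interp} with $m=2n$ and $\rho=2$. Put
$s=\sigma/2R$ and $\varepsilon_1=\eta\,\varepsilon_0(2s)^{2n-2}$.

Fix $j$. The equation for $u_{j\bar j}$ involves only derivatives in the variable $z_j$. Testing
it against products and using Fubini's theorem, we see that $u$ restricts to a weak solution on
almost every disc parallel to the $z_j$-axis. This restriction is analytic by lemma
\ref{Lem:disc}. Among the discs meeting the cube $[-s,s]^{2n}$, those of energy $>\varepsilon_0$
form a proportion at most $\eta$. On each of the others, $u$ has the holomorphic extension given
by lemma \ref{Lem:disc}.

The segments of the cube in the directions $\mathrm{Re}\,z_j$ and $\mathrm{Im}\,z_j$ lie in these
discs, and $Rs+s<\sigma$. So the components of $x\mapsto u(sx)$, divided by
$1+\max_{p\in N}|p|$, satisfy the hypotheses of lemma \ref{Lem:interp}. \eop

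Let $u$ be a weak solution on $X$, and let $S$ be the closed set of points near which $u$ is not
real-analytic. By scaling there is $\varepsilon_2=\varepsilon_2(n,N,B)>0$ such that, in any chart,
\[
\liminf_{r\to0}\ r^{2-2n}\int_{|z-x|<r}|\nabla u|^2\geq\varepsilon_2
\qquad\mbox{for all }x\in S. \tag{3.1}
\]
Since $|\nabla u|^2$ is locally integrable, the set where this density is positive is
$\HH^{2n-2}$-null ([EG92], 2.4.3). Therefore
\[
\HH^{2n-2}(S)=0. \tag{3.2}
\]
With remark \ref{Rem:hol}, this proves the first assertion of theorem \ref{The:nonKahler}.
Until the last step we now take $B=0$. We also take $n\geq2$, as theorems \ref{The:main} and
\ref{The:Hartogs} are clear for $n=1$.

\step{Second}{filling in a limit disc}

Let $V\subset\C^{n-1}$ be a ball, let $W=\{r<|w|<1\}$ with $r>0$, and let $u(z,w)$ be a smooth
pluriharmonic map on $V\times W$. Call $z\in V$ {\it fillable} if $u$ extends to a smooth
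pluriharmonic map on $V'\times\Delta$ for some neighbourhood $V'$ of $z$. The fillable points form
an open set. The extensions are unique by analyticity, and we still denote them by $u$. Fix
$r<r_1<r_2<1$.

\begin{Lem}\label{Lem:fill}
Let $z_k$ be fillable points converging to $z_0\in V$. If the gradients of the maps
$u(z_k,\cdot)$ are locally uniformly bounded on $\Delta$, then $z_0$ is fillable.
\end{Lem}

\pf Let $D=\{|w|<r_2\}$. By elliptic estimates we may assume that $u(z_k,\cdot)$ converges in
$E=C^{2,\alpha}(\overline D,\R^L)$ to a harmonic map $v_0$. The operator
$\tau(v)=v_{w\bar w}-A(v)(v_w,v_{\bar w})$ is an analytic map from a neighbourhood of $v_0$ in $E$
to $C^\alpha(\overline D,\R^L)$. The Dirichlet problem for its linearization at $v_0$ is Fredholm.
Its kernel is a finite-dimensional space of functions analytic in $D$. We can thus choose
$w_1,\dots,w_l\in D\cap W$ such that no nonzero element of the kernel vanishes at all these
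points. Put
\[
\Phi(v)=\big(\tau(v),\ v_{|\partial D},\ v(w_1),\dots,v(w_l)\big).
\]
The derivative of $\Phi$ at $v_0$ is injective and Fredholm, so it has a bounded left inverse
$\ell$. By the inverse function theorem, $\ell\circ\Phi$ is an analytic diffeomorphism from a
neighbourhood of $v_0$ onto an open subset of $E$.

The data
\[
b(z)=\big(0,\ u(z,\cdot)_{|\partial D},\ u(z,w_1),\dots,u(z,w_l)\big)
\]
involve only the values of $u$ on $V\times W$. They depend analytically on $z\in V$, and
$b(z_0)=\Phi(v_0)$. Hence $v(z)=(\ell\circ\Phi)^{-1}(\ell\,b(z))$ defines an analytic map from a
ball $V'\ni z_0$ to $E$. Put $\tilde u(z,w)=v(z)(w)$. This map is $C^2$ on $V'\times D$, and its
derivatives of order $\leq2$ are analytic in $z$ for each fixed $w$.

Fix a large $k$. For $z$ near $z_k$, the map $u(z,\cdot)$ is close to $v_0$ and
$\Phi(u(z,\cdot))=b(z)$, so $v(z)=u(z,\cdot)$. For these $z$ we therefore have three identities:
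$\Pi(\tilde u)=\tilde u$, the system $(1.1)$ for $\tilde u$, and $\tilde u=u$ when
$w\in D\cap W$. Each is analytic in $z$ for fixed $w$, so each holds for all $z\in V'$. Thus
$\tilde u$ is the required extension. \eop

\step{Third}{the logarithmic energy of the slices}

This is the central step. As in [Iva92], the discs over fillable points have bounded energy, and
the only obstacle to filling further is the concentration of this energy. The analytic cycles
used there to cross the obstacle are not available for a Riemannian target. We show instead that
concentration occurs only at the poles of a plurisubharmonic function. Potential theory is
applied to the areas of the slices in [Iva04]. Here the areas are constant up to boundary terms,
and we use a quantity which is quadratic in $T_u$.

\begin{Prop}\label{Prop:key}
In the setting of the second step, suppose that some point of $V$ is fillable. Then $u$ extends
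to a weakly pluriharmonic map on $V\times\Delta$ whose energy current is closed. The extension is
smooth on $U\times\Delta$, where $U\subset V$ is a domain with pluripolar complement.
\end{Prop}

\pf Let $U$ be a connected component of the set of fillable points, and put $P=V\setminus U$. The
form $T=T_u$ is smooth, closed and semipositive on $(U\times\Delta)\cup(V\times W)$. The manifold
$V\times W$ is Stein and has no cohomology in degree $2$, so $T=dd^c\psi$ on it with $\psi$
smooth. Let $\chi(w)$ be smooth, equal to $0$ for $|w|\leq r_1$ and to $1$ for $|w|\geq r_2$. Put
\[
\Theta=T-dd^c(\chi\psi),
\]
and extend it by $0$ to $|w|\geq r_2$. This is a smooth closed real $(1,1)$-form on
$(U\times\C)\cup(V\times\{|w|>r\})$, equal to $T$ where $|w|<r_1$.

Fix a ball $V'\Subset V$ meeting $U$. The constants below are uniform for $z\in U\cap V'$. The
coefficients of $\Theta$ are bounded on $V'\times\{|w|\geq r_1\}$. The restriction of $\Theta$ to
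$\{z\}\times\C$ is thus a measure $\Theta_z=\mu_z+\beta_z$, where
\[
\mu_z={\textstyle\frac12}|\nabla_wu(z,w)|^2\,{\bf 1}_{\{|w|<r_1\}}\,d\lambda(w),
\]
$d\lambda$ is the Lebesgue measure, and $\beta_z$ has bounded density and support in $\Delta$. By
Stokes' theorem, $\int_\C\Theta_z$ is constant on the connected set $U$. Therefore
\[
\mu_z(\Delta)\leq C. \tag{3.3}
\]

Define smooth functions on $U\times\C$ and on $U$ by
\[
p(z,w)=\int_\C\log|w-\zeta|\ \Theta_z(\zeta),\qquad e(z)=\int_\C p(z,w)\ \Theta_z(w).
\]
The function $p$ is the direct image of the current $\log|w-\zeta|\,\Theta(z,\zeta)$ under the
map $(z,w,\zeta)\mapsto(z,w)$, which is proper on its support. Since $\Theta$ is closed, the
Lelong-Poincar\'e formula shows that $dd^cp$ is the direct image of $[w=\zeta]\wedge\Theta$. In
other words, $dd^cp=\Theta$. Next, $e$ is the direct image of $p\,\Theta$ under
$\mathrm{pr}:(z,w)\mapsto z$, so
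\[
dd^ce=\mathrm{pr}_*(\Theta\wedge\Theta)\geq-C_1\,dd^c|z|^2\qquad\mbox{on }U\cap V'. \tag{3.4}
\]
The equality is the usual curvature formula for a Deligne pairing. The inequality holds because
$\Theta\wedge\Theta=T\wedge T\geq0$ where $|w|<r_1$, and $\Theta$ is bounded elsewhere.

By $(3.3)$, the terms of $e(z)$ which involve $\beta_z$ are bounded. The function
$\log(|w-\zeta|/2)$ is negative on $\Delta\times\Delta$. Hence, for every disc $D$ of radius
$\delta<1$,
\[
e(z)\leq C+\iint\log\frac{|w-\zeta|}{2}\,d\mu_z(w)\,d\mu_z(\zeta)
\leq C+\mu_z(D)^2\log\delta. \tag{3.5}
\]

We claim that $e(z)\to-\infty$ when $z\in U$ tends to a point $z_0\in P\cap V'$. Otherwise $e$ is
bounded below along some sequence $z_k\to z_0$. By $(3.5)$ there is then a $\delta>0$ such that
$\mu_{z_k}(D)\leq\varepsilon_0/2$ for all $k$ and all discs $D$ of radius $\delta$. By lemma
\ref{Lem:disc}, the gradients of $u(z_k,\cdot)$ are locally uniformly bounded on $\{|w|<r_1\}$.
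The same is true on $W$, since $u$ is smooth on $V\times W$. By lemma \ref{Lem:fill}, $z_0$ is
fillable. Being in the closure of the component $U$, it lies in $U$, a contradiction.

Now put $h=e+C_1|z|^2$ on $U\cap V'$ and $h=-\infty$ on $P\cap V'$. By the claim, $h$ is upper
semicontinuous. It satisfies the local mean value inequality on complex lines, by $(3.4)$ at
points of $U$ and trivially at points of $P$. So $h$ is plurisubharmonic on $V'$, it is not
identically $-\infty$, and $P\cap V'=\{h=-\infty\}$.

Finally, $\varphi=p+\chi\psi$ satisfies $dd^c\varphi=T\geq0$ on $U\times\Delta$. By $(3.3)$ it is
locally bounded above near the closed pluripolar set $P\times\Delta$. It therefore extends to a
plurisubharmonic function on $V\times\Delta$, and $T$ has locally finite mass there. We conclude
by applying lemma \ref{Lem:removal} to $P\times\Delta$. \eop

\begin{Cor}\label{Cor:null}
Let $\Sigma\subset X$ be closed with $\HH^{2n-2}(\Sigma)=0$. Every smooth pluriharmonic map
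$u:X\setminus\Sigma\to N$ is weakly pluriharmonic on $X$, and $T_u$ is closed on $X$.
\end{Cor}

\pf Work in a chart centred at a point of $\Sigma$. The projection
$\C^n\setminus\{0\}\to\PP^{n-1}$ is locally Lipschitz, so it sends $\Sigma\setminus\{0\}$ to a
null set. Some complex line thus meets $\Sigma$ only at $0$, and we take it as the $w$-axis.
After rescaling, $\Sigma$ does not meet $V\times\overline W$ for a small ball $V\ni0$. The
projection of $\Sigma\cap(V\times\overline\Delta)$ to $V$ is closed and null, so fillable points
exist. The extension given by proposition \ref{Prop:key} agrees with $u$ on $U\times W$. By
analyticity it agrees with $u$ on the connected set $(U\times\Delta)\setminus\Sigma$, hence
almost everywhere. \eop

\step{Fourth}{end of the proof of theorem \ref{The:main}}

Let $u$ be weakly pluriharmonic, with singular set $S$. By $(3.2)$ and corollary \ref{Cor:null},
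the current $T=T_u$ is closed. Its Lelong number $\nu(T,x)$ is a constant multiple of the limit
in $(3.1)$. It vanishes off $S$ and is at least $c=c(n,N)>0$ on $S$. By Siu's theorem [Siu74],
$S=\{\nu(T,\cdot)\geq c\}$ is analytic. If $S$ contained a hypersurface $H$, we would have
$T\geq c[H]$ ([Siu74]), which is impossible for a current with $L^1_{\mathrm{loc}}$ coefficients.
This proves 1) and 2).

To prove 3), suppose that $0\in S$ and choose coordinates as in the proof of corollary
\ref{Cor:null}. The point $0\in V$ is not fillable, but it is a limit of points $z_k\in U$. The
maps $u(z_k,\cdot)$ converge smoothly on $W$ and have bounded energy on $\{|w|<r_1\}$ by $(3.3)$.
By lemma \ref{Lem:fill}, their gradients are unbounded there. Rescaling at the maximum points of
the gradients yields a nonconstant harmonic map $\C\to N$ of finite energy. It extends to $\PP^1$
by [SU81].

To prove 4), let $n=2$ and work on a ball whose closure contains a single point $x$ of $S$. Let
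$\pi$ be the blow-up of $x$, with exceptional curve $E$. Off $E$, the energy form of $u\circ\pi$
agrees with the closed positive current $\pi^*T$. By lemma \ref{Lem:removal}, $u\circ\pi$ is
weakly pluriharmonic, and its energy current is
\[
T'=\pi^*T-\nu[E],\qquad\nu=\nu(T,x)\geq c.
\]
By 1), $u\circ\pi$ has finitely many singular points, so the process can be repeated.

The potentials of $T$ and $T'$ are smooth outside finite sets. Thus $T^2$ and $T'^2$ are
well-defined positive measures of finite mass ([Dem97], III.4). Write $T=\theta+dd^cg$ and
$[E]=\gamma+dd^cg'$, where $\theta,\gamma$ are smooth and $g,g',\gamma$ have compact support. We
have $\int\gamma^2=-1$ and $\int\gamma\wedge\pi^*\theta=0$, so Stokes' theorem gives
\[
0\leq\int T'^2=\int(\pi^*\theta-\nu\gamma)^2=\int T^2-\nu^2.
\]
Each blow-up of a singular point lowers this mass by at least $c^2$. After finitely many of them
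no singular point remains. \eop

\step{Fifth}{proof of theorem \ref{The:Hartogs}}

By theorem \ref{The:main}, two weakly pluriharmonic maps on a connected manifold coincide if they
agree on a nonempty open set. We first treat a Hartogs figure
$(V_0\times\Delta)\cup(V\times W)$, where $V$ is now a polydisc and $V_0\subset V$ is a smaller
one. Let $u$ be weakly pluriharmonic on this figure, with singular set $S$. The set
$Y=\{z\in V:\{z\}\times W\subset S\}$ is analytic of codimension $\geq2$ in $V$. Let
$V_1\supset V_0$ be the open set of points of $V$ having a neighbourhood $V'$ such that $u$
extends from $V'\times W$ to a weakly pluriharmonic map on $V'\times\Delta$.

Let $z_0\in V\setminus Y$ be a limit point of $V_1$. The set $S\cap(\{z_0\}\times W)$ is
discrete. So $u$ is smooth on $V'\times W'$ for some ball $V'\ni z_0$ and some annulus
$W'=\{r'<|w|<r''\}\Subset W$. Over $V'\cap V_1$ the singular set of the extension has dimension
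$\leq n-2$, so its part in $\{|w|\leq r''\}$ projects to a relatively closed null set. Hence some
point of $V'$ is fillable for the annulus $W'$, and proposition \ref{Prop:key} shows that
$z_0\in V_1$. As $V\setminus Y$ is connected, $u$ extends to $(V\setminus Y)\times\Delta$. The
union of $Y\times\Delta$ with the singular set of this extension is closed and
$\HH^{2n-2}$-null. By corollary \ref{Cor:null}, $u$ extends to $V\times\Delta$.

Now let $\Omega$ be a domain in a Stein manifold $M$ and let $u$ be weakly pluriharmonic on
$\Omega$. The \'etal\'e space of germs of weakly pluriharmonic maps $M\to N$ is Hausdorff. Let
${\cal R}$ be its component containing the germs of $u$. It is a Riemann domain over $M$ and
carries a tautological weakly pluriharmonic map. What we have just proved applies to every
biholomorphic image of a Hartogs figure and its polydisc, so ${\cal R}$ satisfies the Hartogs
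continuity principle. By the theorems of Oka and Docquier-Grauert [DG60], ${\cal R}$ is Stein. The
inclusion $\Omega\to{\cal R}$ therefore extends to a morphism of Riemann domains from the envelope
of holomorphy to ${\cal R}$. The pull-back of the tautological map is the desired extension. \eop

\step{Sixth}{optimality in theorem \ref{The:nonKahler}}

We use the compact threefolds attached to Kleinian groups (see [Gui07]). Let
$\Gamma\subset PSL_2(\C)$ be a quasi-Fuchsian group isomorphic to the fundamental group of a
closed surface. Let $\Lambda\subset\PP^1$ be its limit set and $\delta$ the Hausdorff dimension of
$\Lambda$. One can choose $\Gamma$ with $\delta$ arbitrarily close to $2$ (see [BJ97]). We
represent elements of $\Gamma$ by matrices of determinant $1$, with operator norm $|\gamma|$.

The group $\Gamma$ acts by left multiplication on $\PP^3$, viewed as the projective space of
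$2\times2$ matrices. The map $M\mapsto MM^*$ induces a continuous equivariant map from $\PP^3$
onto the closed hyperbolic ball, which sends a matrix of rank one to its image in $\PP^1$. Let
$S\simeq\Lambda\times\PP^1$ be the preimage of $\Lambda$, and put $D=\PP^3\setminus S$. The action
of $\Gamma$ on the closed ball minus $\Lambda$ is free, proper and cocompact, so the same holds on
$D$. Thus $N=\Gamma\backslash D$ is a compact complex threefold. Let $q:D\to N$ be the covering
map, and let $F\subset D$ be a compact set whose translates cover $D$.

As $\gamma\to\infty$, every limit of $\gamma/|\gamma|$ has rank one, with kernel and image in
$\Lambda$. Such a limit annihilates no matrix of $D$. By compactness,
$|\gamma M|\geq c\,|\gamma|\,|M|$ for $[M]\in F$ and $\gamma\in\Gamma$. The linear map
$M\mapsto\gamma M$ has singular values $|\gamma|,|\gamma|,|\gamma|^{-1},|\gamma|^{-1}$, so its
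third exterior power has norm $|\gamma|$. On $F$, the second exterior power of the differential
of $\gamma:\PP^3\to\PP^3$ therefore has norm at most $|\gamma|/(c|\gamma|)^3$. If $\omega_N$ is a
Hermitian form on $N$ and $\omega$ is the Fubini-Study form, we get
\[
\int_Dq^*\omega_N\wedge\omega^2\leq\sum_{\gamma\in\Gamma}\int_Fq^*\omega_N\wedge\gamma^*\omega^2
\leq C\sum_{\gamma\in\Gamma}|\gamma|^{-4}.
\]
The series converges: the translates of a small disc of $\PP^1\setminus\Lambda$ are disjoint, and
their spherical areas are at least a constant times $|\gamma|^{-4}$. So $q$ has finite energy.
Since $\HH^5(S)=0$, almost every real line parallel to a coordinate axis misses $S$. It follows
that $q\in L^2_1(\PP^3,N)$, and $q$ is weakly holomorphic.

Every point $x\in S$ is singular. Indeed, choose $\gamma_k$ such that $\gamma_k/|\gamma_k|$ tends
to a matrix $P$ with the same image as $x$. The points $[M]\in D$ with $[PM]=x$ form a nonempty
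open subset of a plane, and $\gamma_k[M]\to x$ for each of them. If $q$ had a limit at $x$, it
would be constant on this set, which is impossible for a covering map.

The singular set of $q$ thus has dimension $\delta+2$. Composing $q$ with the projection
$\PP^3\times\C^{n-3}\to\PP^3$ gives a weakly holomorphic map whose singular set has dimension
$2n-4+\delta$. This completes the proof of theorem \ref{The:nonKahler}. \eop

\begin{center}{\bf References}\end{center}

\bib{Ang90} S. Angenent --- {\it Nonlinear Analytic Semiflows} --- Proc. Roy. Soc. Edinburgh
Sect. A {\bf 115} (1990), 91--107.

\bib{Bet93} F. Bethuel --- {\it On the Singular Set of Stationary Harmonic Maps} ---
Manuscripta Math. {\bf 78} (1993), 417--443.

\bib{BJ97} C. Bishop, P. Jones --- {\it Hausdorff Dimension and Kleinian Groups} --- Acta Math.
{\bf 179} (1997), 1--39.

\bib{Can26} R. Caniato --- {\it Sharp Partial Regularity of Weakly Pseudoholomorphic Maps into
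Projective Algebraic Varieties} --- arXiv:2611.24815.

\bib{Dem97} J.-P. Demailly --- {\it Complex Analytic and Differential Geometry} --- online book,
Institut Fourier, Grenoble.

\bib{DG60} F. Docquier, H. Grauert --- {\it Levisches Problem und Rungescher Satz f\"ur
Teilgebiete Steinscher Mannigfaltigkeiten} --- Math. Ann. {\bf 140} (1960), 94--123.

\bib{EG92} L. C. Evans, R. Gariepy --- {\it Measure Theory and Fine Properties of Functions} ---
CRC Press, 1992.

\bib{ElM84} H. El Mir --- {\it Sur le prolongement des courants positifs ferm\'es} --- Acta Math.
{\bf 153} (1984), 1--45.

\bib{Gui07} A. Guillot --- {\it Sur les \'equations d'Halphen et les actions de $SL_2(\C)$} ---
Publ. Math. IH\'ES {\bf 105} (2007), 221--294.

\bib{Hel91} F. H\'elein --- {\it R\'egularit\'e des applications faiblement harmoniques entre une
surface et une vari\'et\'e riemannienne} --- C. R. Acad. Sci. Paris {\bf 312} (1991), 591--596.

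\bib{Iva92} S. Ivashkovich --- {\it The Hartogs-Type Extension Theorem for Meromorphic Maps into
Compact K\"ahler Manifolds} --- Invent. Math. {\bf 109} (1992), 47--54.

\bib{Iva04} S. Ivashkovich --- {\it Extension Properties of Meromorphic Mappings with Values in
Non-K\"ahler Complex Manifolds} --- Ann. of Math. {\bf 160} (2004), 795--837.

\bib{Mor66} C. B. Morrey --- {\it Multiple Integrals in the Calculus of Variations} --- Springer,
1966.

\bib{Nas66} J. Nash --- {\it Analyticity of the Solutions of Implicit Function Problems with
Analytic Data} --- Ann. of Math. {\bf 84} (1966), 345--355.

\bib{OV90} Y. Ohnita, G. Valli --- {\it Pluriharmonic Maps into Compact Lie Groups and
Factorization into Unitons} --- Proc. London Math. Soc. {\bf 61} (1990), 546--570.

\bib{Pop03} D. Popovici --- {\it A Simple Proof of a Theorem by Uhlenbeck and Yau} ---
arXiv:math/0311031.

\bib{Riv95} T. Rivi\`ere --- {\it Everywhere Discontinuous Harmonic Maps into Spheres} --- Acta
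Math. {\bf 175} (1995), 197--226.

\bib{Riv07} T. Rivi\`ere --- {\it Conservation Laws for Conformally Invariant Variational
Problems} --- Invent. Math. {\bf 168} (2007), 1--22.

\bib{RT04} T. Rivi\`ere, G. Tian --- {\it The Singular Set of $J$-Holomorphic Maps into Projective
Algebraic Varieties} --- J. Reine Angew. Math. {\bf 570} (2004), 47--87.

\bib{Shi86} B. Shiffman --- {\it Complete Characterization of Holomorphic Chains of Codimension
One} --- Math. Ann. {\bf 274} (1986), 233--256.

\bib{Shi94} B. Shiffman --- {\it Separately Meromorphic Mappings into Compact K\"ahler Manifolds}
--- Contributions to Complex Analysis and Analytic Geometry, Vieweg, 1994, 243--250.

\bib{Sib85} N. Sibony --- {\it Quelques probl\`emes de prolongement de courants en analyse
complexe} --- Duke Math. J. {\bf 52} (1985), 157--197.

\bib{Sic69} J. Siciak --- {\it Separately Analytic Functions and Envelopes of Holomorphy of Some
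Lower Dimensional Subsets of $\C^n$} --- Ann. Polon. Math. {\bf 22} (1969), 145--171.

\bib{Siu74} Y.-T. Siu --- {\it Analyticity of Sets Associated to Lelong Numbers and the Extension
of Closed Positive Currents} --- Invent. Math. {\bf 27} (1974), 53--156.

\bib{SU81} J. Sacks, K. Uhlenbeck --- {\it The Existence of Minimal Immersions of $2$-Spheres} ---
Ann. of Math. {\bf 113} (1981), 1--24.

\bib{UY86} K. Uhlenbeck, S.-T. Yau --- {\it On the Existence of Hermitian-Yang-Mills Connections
in Stable Vector Bundles} --- Comm. Pure Appl. Math. {\bf 39} (1986), S257--S293.

\bib{UY89} K. Uhlenbeck, S.-T. Yau --- {\it A Note on Our Previous Paper} --- Comm. Pure Appl.
Math. {\bf 42} (1989), 703--707.

\end{document}
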